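\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Global existence of BV solutions to multiphase MCF]
{Global existence of BV solutions to multiphase mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global-in-time BV solutions to multiphase mean curvature flow from every bounded partition of finite interface energy. The dimension and the number of phases are arbitrary, the surface tensions need only satisfy the triangle inequality, and neither energy convergence nor unit density is assumed. The solutions obey the energy dissipation inequality with the constant $1-\varepsilon$ in place of~$1$, and for equal surface tensions they are smooth almost everywhere. For a dense set of initial data we obtain the sharp constant.
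\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A surface cluster moving by mean curvature flow (MCF) changes its topology in finite time, so a global theory has to be a weak one. The BV formulation, which goes back to Luckhaus and Sturzenhecker~\cite{LS}, has the phases as its only unknown. It encodes the law $V=H$ and Herring's angle condition in one distributional identity on their reduced boundaries. Fischer, Hensel, Laux and Simon~\cite{FHLS} proved weak-strong uniqueness of energy-dissipating BV solutions for planar networks, and Hensel and Laux~\cite{HL} did so for double bubbles in~$\R^3$. The present paper concerns the other half of this theory: whether BV solutions exist once the strong solution has ceased to.

\medskip

The known general existence theorems are conditional. Minimizing movements~\cite{LS}, thresholding~\cite{LO} and the Allen--Cahn approximation~\cite{LSi} yield BV solutions provided that no interface energy is lost in the limit. The unconditional constructions yield a varifold which may be larger than the interface of the partition. This is the case for the Brakke flows of Kim and Tonegawa~\cite{KiT}, Stuvard and Tonegawa~\cite{ST}, and Laux and Takasao~\cite{LT}; see~\cite{HL2,Ta,DS} for two phases. The excess consists of higher multiplicities and of sheets with the same phase on both sides. We call it the \emph{hidden interface}. It takes part in the balance of forces at junctions and therefore cannot be erased afterwards. It also blocks the use of Brakke's almost everywhere regularity theorem~\cite{Br,KaT,To}. In~\cite{ST} it is excluded for a short time under a bound on the initial density ratios. For two phases it can be avoided if the level set flow does not fatten~\cite{Il,ES4,UL,ADMS}, by arguments which rest on the comparison principle.

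\medskip

We prove that BV solutions exist for all times and all bounded initial partitions. For equal surface tensions they are smooth almost everywhere. To our knowledge, for three or more phases in dimension $d\geq3$, neither global BV solutions nor global almost everywhere smooth solutions were known to exist, even from a general smooth double bubble. The equation holds exactly. The price is an error in the energy inequality, which can be prescribed to be arbitrarily small.

\medskip

The obvious attempt is Ilmanen's~\cite{Il}: restart the flow from the partition whenever the hidden energy exceeds a threshold, and send the threshold to zero. Without uniqueness this does not suffice, because the approximations may contain thinner and thinner layers which are visible at every stage and hidden in the limit. We therefore destroy such layers while they are still visible. We cut a small flat cylinder out of the layer and let its two halves and its exterior evolve separately. The partition does not jump, all pieces move by mean curvature, and the halves soon disappear. What remains is a layer with a hole, and such a layer bursts however small the hole is. This last effect is a relative of Brakke's lemma on popping soap films~\cite{Br} and of White's expanding hole theorem~\cite{Wh}. A burst releases much more energy than the cut has cost, which bounds the number of cuts. Cuts are needed on infinitely many scales, and fine cuts must not undo coarse ones. We schedule them by a finite injury priority argument, a device borrowed from recursion theory~\cite{Fr}.

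\section{Main results}

Throughout, $d\geq2$, $n:=d-1$, and $P\geq2$. The surface tensions form a symmetric matrix $\sigma\in\R^{P\times P}$ with
\begin{equation}\label{eq:sigma}
\sigma_{i,i}=0,\qquad \sigma_{i,j}>0\ \text{ for } i\neq j,\qquad \sigma_{i,j}\leq\sigma_{i,k}+\sigma_{k,j}.
\end{equation}
The energy measure $\mu_\chi$, the energy $E[\chi]$ and the solution concept are recalled in Subsection~\ref{sec:def}.

\begin{theorem}[Global existence]\label{thm:main}
Let $\chi^0$ be a partition of $\R^d$ which is constant outside a ball $B_{R_0}$. Let $\varepsilon\in(0,1)$, and let $g\colon(0,\infty)\to(0,1]$ be nondecreasing. Then there is a BV solution $\chi$ on $[0,\infty)$ in the sense of Definition~\ref{def:BV}, with initial datum $\chi^0$, velocity $V$ and interfaces in $\overline{B_{R_0+1}}$, which has the following properties.
\begin{itemize}[leftmargin=0.7cm]
\item[i)] For all $T>0$,
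\begin{equation}\label{eq:EDI}
E[\chi(T)]+(1-\varepsilon)\int_0^T\!\!\int|V|^2\dd\mu_{\chi(t)}\dd t\leq E[\chi^0].
\end{equation}
\item[ii)] There is a measure $S\geq0$ on $\R^d\times[0,\infty)$, concentrated on countably many times and satisfying $S(\R^d\times[0,t])\leq g(t)$ for all $t>0$, such that
\begin{equation}\label{eq:localEDI}
\int\phi\dd\mu_{\chi(t)}\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+V\cdot\nabla\phi-\phi|V|^2\big)\dd\mu_{\chi(t)}\dd t+\int_{\R^d\times[t_1,t_2]}\phi\dd S
\end{equation}
for $t_1=0$ and a.e.\ $t_1>0$, all $t_2>t_1$, and all $0\leq\phi\in C^1(\R^d\times[0,\infty))$.
\item[iii)] Suppose that all surface tensions are equal. Then for a.e.\ $t$ and $\mu_{\chi(t)}$-a.e.\ $x$ there is a space-time neighborhood of $(x,t)$ in which $S$ vanishes and the interface is a smooth hypersurface moving by mean curvature.
\end{itemize}
\end{theorem}

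\begin{proof}
Section~\ref{sec:relaxed} provides a compact class of flows with hidden interfaces. Section~\ref{sec:local} shows how to remove a hidden interface locally. The solution is constructed, and i) and ii) are proved, in Section~\ref{sec:global}. Item iii) is proved in Section~\ref{sec:regularity}.
\end{proof}

In particular, every smoothly evolving double bubble of~\cite{HL} can be continued for all times as a BV solution. The solution concept of~\cite[Definition~13]{FHLS}, which is the one used in~\cite{HL}, adds to Definition~\ref{def:BV} the inequality~\eqref{eq:EDI} with $\varepsilon=0$. We reach this class for a dense set of data.

\begin{theorem}[Sharp energy inequality for dense data]\label{thm:dense}
Let $\chi^0$ be as in Theorem~\ref{thm:main}, and let $\varepsilon'>0$. There is a partition $\tilde\chi^0$ which equals $\chi^0$ outside a ball of radius $\varepsilon'$, satisfies $|E[\tilde\chi^0]-E[\chi^0]|\leq\varepsilon'$, and is the initial datum of a BV solution on $[0,\infty)$ for which~\eqref{eq:EDI} holds with $\varepsilon=0$ for all $T>0$.
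\end{theorem}

Let us state the limits of these results. We do not know whether $\varepsilon=0$ is possible for every datum. We do not claim that $S=0$, nor that our solutions are limits of the schemes mentioned above. In Theorem~\ref{thm:dense}, the error $S$ is compensated by a small additional set which loses energy faster than the equation accounts for. The two theorems are thus related much as the existence results for weak and for admissible solutions of the Euler equations are, cf.~\cite{SzW}.

\subsection{Definition of a BV solution}\label{sec:def}

\begin{definition}[Partition]
Let $\ee_1,\dots,\ee_P$ be the standard basis of $\R^P$. A \emph{partition} of an open set $U\subset\R^d$ is a map $\chi\in BV_{\mathrm{loc}}(U;\{\ee_1,\dots,\ee_P\})$. Its interfaces, energy measure and energy are
\[
I_{i,j}:=\partial^*\{\chi_i=1\}\cap\partial^*\{\chi_j=1\},\qquad
\mu_\chi:=\sum_{i<j}\sigma_{i,j}\Hm^n\res I_{i,j},\qquad E[\chi]:=\mu_\chi(U).
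\]
A partition of $\R^d$ is \emph{bounded} if it is constant outside a ball.
\end{definition}

\begin{definition}[BV solution, cf.~\cite{LS,LO}]\label{def:BV}
A family of partitions $\chi\in C([0,\infty);L^1_{\mathrm{loc}}(\R^d))$ with $\sup_tE[\chi(t)]<\infty$ is a \emph{BV solution} with initial datum $\chi(0)$ if there is a vector field $V\in L^2(\mu_{\chi(t)}\dd t;\R^d)$, parallel to the unit normal $\nu$ of the interfaces, such that
\begin{equation}\label{eq:transport}
\partial_t\chi_i+V\cdot\nabla\chi_i=0,\qquad i=1,\dots,P,
\end{equation}
in the sense of distributions, and such that for all $B\in C^1_{\mathrm{cpt}}(\R^d\times[0,\infty);\R^d)$
\begin{equation}\label{eq:motion}
\int_0^\infty\!\!\int(\mathrm{Id}-\nu\otimes\nu):\nabla B\dd\mu_{\chi(t)}\dd t=-\int_0^\infty\!\!\int V\cdot B\dd\mu_{\chi(t)}\dd t .
\end{equation}
\end{definition}

\subsection{Notation and quoted results}
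We normalize $\min_{i\neq j}\sigma_{i,j}=1$, so that $|\nabla\chi_i|\leq\mu_\chi$, and put $\bar\sigma:=\max\sigma_{i,j}$. By~\eqref{eq:sigma}, $\mu_\chi$ is the least upper bound of the measures $|\nabla\sum_i\sigma_{k,i}\chi_i|$, $1\leq k\leq P$. Hence it is lower semicontinuous on open sets under $L^1_{\mathrm{loc}}$ convergence. We write $\mu(\phi)=\int\phi\dd\mu$, $x=(x',x_d)$ and $\Pi=\{x_d=0\}$, and $\omega_n$ is the volume of the unit ball in $\R^n$. Convergence of measures is weak-$*$ convergence.

We call a Radon measure \emph{admissible} if it has the form $\theta\Hm^n\res\Sigma$ with $\Sigma$ countably $n$-rectifiable and $\theta\geq1$. If all surface tensions are equal, we also require $\theta$ to be integer-valued. Such a measure is identified with its varifold. We use the following known results.

\begin{itemize}[leftmargin=0.9cm]
\item[(A)] \emph{Allard's compactness theorem} \cite[42.7, 42.8]{Si}. If admissible measures with locally uniformly bounded first variations converge to $\mu$, then $\mu$ is admissible and the varifolds converge.
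\item[(L)] \emph{Level set flow} \cite{ES1}, \cite[\S10]{Il}, \cite{AS}. The level set flow $K\mapsto K_t$ of compact sets is a monotone, translation invariant semigroup. Disjoint compact sets evolve independently, and their distance does not decrease. A Brakke flow in $\R^d$ with $\supp\mu_0\subset K$ satisfies $\supp\mu_t\subset K_t$.
\item[(C)] \emph{Convex bodies} \cite{Hu1,GH,ES3}. If $K$ is a convex body, then $K_t$ is convex and Hausdorff continuous up to a time $T_K$, at which it is a point. Afterwards it is empty. For $0<t<T_K$ the boundaries $\partial K_t$ form a smooth, strictly convex MCF, and $K_t\subset\inte K_s$ for $s<t$.
\item[(R)] \emph{Brakke's regularity theorem} \cite{Br,KaT,To}. Suppose that an integral Brakke flow in an open set has density one $\mu_t$-a.e.\ for a.e.~$t$. Then for a.e.\ $t$ and $\mu_t$-a.e.\ $x$, its support is a smooth MCF near $(x,t)$.
\end{itemize}

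\section{Flows with hidden interfaces and sources}\label{sec:relaxed}

The arguments of this section are adaptations of known ones. We include them because we need general surface tensions and a source term.

\begin{definition}[Relaxed flow]\label{def:relaxed}
Let $U\subset\R^d$ be open, and let $S\geq0$ be a Radon measure on $U\times[0,T]$. A family $(\mu_t)_{t\in[0,T]}$ of Radon measures on $U$ with locally uniformly bounded mass is a \emph{relaxed flow with source $S$} if the following holds.
\begin{itemize}[leftmargin=0.7cm]
\item[i)] For a.e.\ $t$, the measure $\mu_t$ is admissible and has a generalized mean curvature vector $H$ normal to its tangent planes. Moreover $H\in L^2_{\mathrm{loc}}(U\times[0,T],\mu_t\dd t)$.
\item[ii)] For all $t_1<t_2$ and all $0\leq\phi\in C^1_{\mathrm{cpt}}(U\times[0,T])$,
\begin{equation}\label{eq:brakke}
\mu_t(\phi)\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+H\cdot\nabla\phi-\phi|H|^2\big)\dd\mu_t\dd t+\int_{U\times[t_1,t_2]}\phi\dd S .
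\end{equation}
\end{itemize}
The flow \emph{carries} a family of partitions $\chi\in C([0,T];L^1_{\mathrm{loc}}(U))$ if $\mu_{\chi(t)}\leq\mu_t$ for all $t$, and $\partial_t\chi$ is a Radon measure which is absolutely continuous with respect to $\mu_t\dd t$.
\end{definition}

A relaxed flow without source is a Brakke flow. The first lemma follows Mugnai and R\"oger~\cite{MR} and Stuvard and Tonegawa~\cite{ST}.

\begin{lemma}\label{lem:transport}
If a relaxed flow carries $\chi$, then $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ for all $i$. In particular, $|\partial_t\chi_i|\leq|H|\,\mu_t\dd t$.
\end{lemma}

\begin{proof}
Put $m:=\mu_t\dd t$. The function $\chi_i$ is locally of bounded variation in space-time, and $|D\chi_i|=\Hm^d\res\Sigma\ll m$, where $\Sigma$ is the space-time reduced boundary. The distribution $\lambda:=\partial_tm+\nabla\cdot(Hm)$ is a Radon measure, since $S-\lambda\geq0$ by~\eqref{eq:brakke}.

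We differentiate $m$, $Hm$ and $|\lambda|$ with respect to $\Hm^d\res\Sigma$. At $\Hm^d$-a.e.\ $X\in\Sigma$ we have $|\lambda|(B_r(X))=O(r^d)$, and the $d$-dimensional blow-ups of $m$ and $Hm$ are $c\,\Hm^d\res T_X\Sigma$ and $cH(X)\Hm^d\res T_X\Sigma$, with $0<c<\infty$. Testing $\lambda$ with $r^{1-d}\psi((\cdot-X)/r)$ and letting $r\to0$ gives
\[
\int_{T_X\Sigma}(H(X),1)\cdot D\psi\dd\Hm^d=0\qquad\text{for all }\psi\in C^1_{\mathrm{cpt}}(\R^{d+1}).
\]
Thus $(H,1)$ is tangent to $\Sigma$, which is the assertion.
\end{proof}

\begin{lemma}[Compactness, cf.~{\cite[\S7]{Il}}]\label{lem:compact}
Let $(\mu^k_t)$ be relaxed flows in $U$ on $[0,T]$ whose masses and sources $S^k$ are locally uniformly bounded. Along a subsequence, $S^k\to S$ and $\mu^k_t\to\mu_t$ for every $t$, where $(\mu_t)$ is a relaxed flow with source $S$. The varifolds converge in measure with respect to $t$. On every time interval, $H^k\mu_t^k\dd t\to H\mu_t\dd t$ and the $L^2$ norm of the mean curvature is lower semicontinuous. If the flows carry $\chi^k$, then in addition $\chi^k\to\chi$ in $C([0,T];L^1_{\mathrm{loc}})$, and the limit flow carries $\chi$.
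\end{lemma}

\begin{proof}
For $\psi\in C^1_{\mathrm{cpt}}(U)$ we have $H\cdot\nabla\psi^2-\psi^2|H|^2\leq2|\nabla\psi|^2-\frac12\psi^2|H|^2$. Hence~\eqref{eq:brakke} bounds both $\iint\psi^2|H^k|^2\dd\mu^k_t\dd t$ and the pointwise variation of $t\mapsto\mu^k_t(\psi^2)$. Helly's theorem and a diagonal argument give $\mu^k_t\to\mu_t$ for all $t$.

Let $U'\subset\subset U$ and $f_k(t):=\int_{U'}|H^k|^2\dd\mu^k_t$. By Fatou's lemma, for a.e.\ $t$ some subsequence of $f_k(t)$ is bounded. By (A), $\mu_t$ is then admissible in $U'$, and the varifolds converge there along every such subsequence. Since $|\{f_k>\Lambda\}|\leq C/\Lambda$, they converge in measure with respect to $t$.

Now regard $H^k\mu^k_t\dd t$ as measures in the variables $(x,T_x\mu^k_t,t)$. Their densities are locally bounded in $L^2$. A limit therefore has a locally square integrable density $H$ with respect to the limit varifolds, and the norms are lower semicontinuous. By rectifiability, $H$ is a function of $(x,t)$. The first variation formula and the normality of $H^k$ are linear conditions on these measures, so they pass to the limit. So does~\eqref{eq:brakke}, whose last term is upper semicontinuous.

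By Lemma~\ref{lem:transport}, the $\chi^k$ are uniformly $\frac12$-H\"older continuous with values in $L^1_{\mathrm{loc}}$. They are also bounded in $BV_{\mathrm{loc}}$, so a subsequence converges. Lower semicontinuity gives $\mu_{\chi(t)}\leq\mu_t$. Finally, $|\partial_t\chi_i|$ is bounded by a limit of $|H^k|\mu^k_t\dd t$, which is absolutely continuous with respect to $\mu_t\dd t$ by the $L^2$ bound.
\end{proof}

\begin{proposition}\label{prop:free}
For every bounded partition $\chi^0$ there is a relaxed flow without source in $\R^d$ on $[0,\infty)$ which carries a family $\chi$ and satisfies $\chi(0)=\chi^0$ and $\mu_0=\mu_{\chi^0}$. We call it a \emph{free flow} from $\chi^0$.
\end{proposition}

\begin{proof}
We use Ilmanen's elliptic regularization~\cite{Il}; see also~\cite{SW,Ta}.

\textit{Step 1: Translating solutions.} Let $E_0:=E[\chi^0]$ and $\lambda>0$. Minimize $\int_{\{z>-1\}}e^{-z/\lambda}\dd\mu_u$ among all partitions $u$ of $\R^d\times\R$ with $u(x,z)=\chi^0(x)$ for $z<0$. A minimizer exists by lower semicontinuity. Comparison with the cylinder over $\chi^0$ gives
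\begin{equation}\label{eq:cyl}
\int_{\{z\geq0\}}e^{-z/\lambda}\dd\mu_u\leq\lambda E_0 .
\end{equation}
Inner variations show that $\mu_u$ has mean curvature $H=-e_z^\perp/\lambda$ in $\{z>0\}$.

Let $\alpha$ and $\beta$ be the projections of $|e_z^{\mathrm{tan}}|^2\mu_u$ and $|e_z^\perp|^2\mu_u$ to the half-line $\{z>0\}$. Slabs have finite mass, so we may test the first variation with $\xi(z)e_z$. This gives $\beta=-\lambda\alpha'$. Thus $\alpha$ is a nonincreasing function, and the left hand side of~\eqref{eq:cyl} equals $\mu_u(\{z=0\})+\lambda\alpha(0+)$. Consequently, for all intervals $J\subset[0,\infty)$,
\begin{equation}\label{eq:slab}
\int_{\{z\geq0\}}|e_z^\perp|^2\dd\mu_u\leq\lambda E_0,\qquad \mu_u(\R^d\times J)\leq(|J|+\lambda)E_0 .
\end{equation}
By the Cauchy--Schwarz inequality, $|\partial_zu_i|(\R^d\times J)\leq E_0\sqrt{\lambda(|J|+\lambda)}$.

Testing the first variation with $\phi e_z$ gives
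\[
-\frac1\lambda\int\partial_z\phi\dd\mu_u=\int\big(H\cdot\nabla\phi-\phi|H|^2\big)\dd\mu_u .
\]
Hence the energy measures of $u^\lambda(x,z,t):=u(x,z+t/\lambda)$ form a relaxed flow without source in $\R^d\times(0,1)$, which carries $u^\lambda$.

\textit{Step 2: The limit $\lambda\to0$.} Lemma~\ref{lem:compact} in dimension $d+1$ gives a limit flow $(\bar\mu_t)$. By the bound on $\partial_zu$, the partitions it carries are of the form $\chi(x,t)$, with $\chi(0)=\chi^0$. Fix $0\leq\xi\in C^1_{\mathrm{cpt}}(0,1)$ with $\int\xi=1$, and put $\mu_t(\phi):=\bar\mu_t(\phi(x)\xi(z))$.

By~\eqref{eq:slab}, $e_z$ is tangent to $\bar\mu_t$ for a.e.\ $t$. Then $H\cdot e_z=0$, and testing with $\phi e_z$ gives $\partial_z\bar\mu_t=0$. So $\bar\mu_t=\mu_t\otimes\mathrm dz$ for a.e.\ $t$. By slicing, $\mu_t$ is admissible and has the same mean curvature. Hence $(\mu_t)$ is a relaxed flow without source which carries $\chi$. Finally, $\mu_0\geq\mu_{\chi^0}$, and $\mu_0(\R^d)\leq E_0$ by~\eqref{eq:slab}. Thus $\mu_0=\mu_{\chi^0}$.
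\end{proof}

\section{Local construction at a hidden interface}\label{sec:local}

\subsection{Cuts and buffers}

\begin{definition}[Cut]
A \emph{cut} $(C,a)$ consists of a compact solid circular cylinder $C\subset\R^d$ and a phase $a\in\{1,\dots,P\}$. Let $D^\pm$ be the two closed halves into which the middle cross-section divides $C$. The \emph{buffer} of the cut at age $t>0$ is the open set
\[
G_t:=\inte C_t\setminus(D^+_t\cup D^-_t).
\]
It is empty for $t\geq T_C$. We call $C_{T_C}$ the \emph{extinction point} of the cut.
\end{definition}

\begin{lemma}\label{lem:buffer}
Let $(C,a)$ be a cut, and let $s>0$.
\begin{itemize}[leftmargin=0.7cm]
\item[i)] The sets $D^\pm_s$ are disjoint subsets of $\inte C_s$. If $s<T_C$, then $G_s$ is nonempty and connected, and it has lower density at least $\frac12$ at each point of $\overline{G_s}$.
\item[ii)] A compact subset of $G_s$ lies in $G_t$ for all $t$ near $s$. A closed ball which misses $\overline{G_s}$ and the extinction point has distance at least some $\gamma>0$ from $G_t$ for all $t$ near $s$.
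\item[iii)] If a bounded partition equals $\ee_c$ in $G_s$, then every free flow from it satisfies $\mu_t(G_{s+t})=0$ and $\chi(t)=\ee_c$ in $G_{s+t}$ for all $t\geq0$.
\item[iv)] If $C'$ is a convex body with $\dist(C',G_s)\geq\gamma>0$, then $\dist(C'_t,G_{s+t})\geq\gamma$ for all $t\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $D_s^\pm\subset\inte D^\pm$ and $D^\pm_s\subset C_s$. If $\partial D^\pm_s$ touched $\partial C_s$ for a small $s>0$, the strong maximum principle would give $D^\pm=C$. So $D^\pm_s+B_r\subset C_s$ for some $r>0$, and this inclusion persists by (L). Now i) and ii) follow from (C).

In iii), $\supp\mu_0$ is the disjoint union of compact subsets of $D_s^+$, of $D_s^-$ and of $\R^d\setminus\inte C_s$. The last one misses $C_{s+h}$ for all $h>0$, so its level set flow misses $\inte C_{s+t}$. Hence $\mu_t(G_{s+t})=0$ by (L). All derivatives of $\chi$ therefore vanish in the connected space-time set swept out by the buffers.

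In iv), we may assume $s<T_C$. Since $C'$ is connected, either $\dist(C',C_s)\geq\gamma$, or $C'+B_\gamma$ lies in $D^+_s$ or in $D^-_s$. Each of these relations persists by (L).
\end{proof}

\begin{construction}[Restart with cuts]\label{con:cut}
Let $\chi$ be a bounded partition, let $\mu\geq\mu_\chi$, and let $(C_i,a_i)$ be finitely many disjoint cuts. Let $\chi'$ equal $\ee_{a_i}$ in each $C_i$, and $\chi$ elsewhere. Let $\chi^{i,\pm}$ equal $\chi$ in $D_i^\pm$, and $\ee_{a_i}$ elsewhere. Take free flows $(\chi'(t),\mu'_t)$ and $(\chi^{i,\pm}(t),\mu_t^{i,\pm})$ from these partitions. Put $\mu_0:=\mu$ and
\[
\chi(t):=\chi'(t)+\sum_{i,\pm}\big(\chi^{i,\pm}(t)-\ee_{a_i}\big)\quad(t\geq0),\qquad \mu_t:=\mu'_t+\sum_{i,\pm}\mu^{i,\pm}_t\quad(t>0).
\]

As in the proof of Lemma~\ref{lem:buffer}, we have $\mu'_t=0$ and $\chi'(t)=\ee_{a_i}$ in $\inte(C_i)_t$. Likewise $\mu^{i,\pm}_t=0$ and $\chi^{i,\pm}(t)=\ee_{a_i}$ outside $(D^\pm_i)_t$. Hence $\chi(t)$ is a partition, $\chi(0)=\chi$, and the summands of $\mu_t$ have disjoint supports for $t>0$. It follows that $(\mu_t)$ is a relaxed flow which carries $\chi(\cdot)$. Its source is $\varsigma\otimes\delta_{t=0}$, where
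\[
\varsigma:=\bar\sigma\sum_i\big(\Hm^n\res\partial C_i+\Hm^n\res\partial D_i^++\Hm^n\res\partial D_i^-\big).
\]
We call $\varsigma(\R^d)$ the \emph{cost} of the cuts.

We say that a flow \emph{respects} a buffer of phase $a$ at time $t$ if $\mu_t=0$ and $\chi(t)=\ee_a$ in it. The flow just constructed respects the buffers of the cuts $(C_i,a_i)$ at all positive times. It also has the following property.
\begin{itemize}[leftmargin=0.9cm]
\item[$(*)$] Let $G_s$ be the buffer of another cut, of phase $c$. Suppose that $\chi=\ee_c$ in $G_s$, and that every $C_i$ with $a_i\neq c$ misses $G_s$. Then the flow respects $G_{s+t}$ at each time $t>0$.
\end{itemize}
Indeed, each of the partitions $\chi'$ and $\chi^{i,\pm}$ is then constant in $G_s$, so Lemma~\ref{lem:buffer}~iii) applies to each of them. \hfill$\diamondsuit$
\end{construction}

\subsection{Bursting of a punctured layer}

\begin{lemma}\label{lem:burst}
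Let $(\mu_t)$ be a relaxed flow without source in $B_{1/2}$, with $\supp\mu_0\subset\Pi$. Then $\mu_{0+}:=\lim_{t\downarrow0}\mu_t$ exists, satisfies $\mu_{0+}\leq\mu_0$, and is a constant multiple of $\Hm^n\res(\Pi\cap B_{1/2})$.
\end{lemma}

\begin{proof}
For $\psi\in C^\infty_{\mathrm{cpt}}(B_{1/2})$ the function $\mu_t(\psi^2)-Ct$ is nonincreasing. This gives the first two claims. Let $\nu$ be the unit normal of $\mu_t$, and let $q:=(1-\nu_d^2)^{1/2}$. By Young's inequality,
\[
(\mathrm{Id}-\nu\otimes\nu):\nabla^2(x_d^2\psi^2)\geq\psi^2q^2-Cx_d^2\,\mathbf 1_{\supp\psi}.
\]
Test~\eqref{eq:brakke} with $x_d^2\psi^2$ and use the first variation formula. Since $\mu_0(x_d^2\psi^2)=0$,
\[
\mu_t(x_d^2\psi^2)+\int_0^t\!\!\int\psi^2q^2\dd\mu_s\dd s\leq C\int_0^t\!\!\int_{\supp\psi}x_d^2\dd\mu_s\dd s .
\]
The right hand side is $O(t)$, so $\mu_t(x_d^2\psi^2)=O(t)$ for every $\psi$. Inserting this into the right hand side shows that $\int_0^t\!\int\psi^2q^2\dd\mu_s\dd s=O(t^2)$ for every $\psi$.

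Let $Y\in C^1_{\mathrm{cpt}}(B_{1/2};\R^d)$ with $Y_d=0$. Then $|\nu\otimes\nu:\nabla Y|\leq q|\nabla Y|$. Since $H$ is normal, also $|H\cdot Y|\leq q|H||Y|$. The first variation formula and the Cauchy--Schwarz inequality give
\[
\bigg|\frac1t\int_0^t\!\!\int\nabla\cdot Y\dd\mu_s\dd s\bigg|\leq C\bigg(\int_0^t\!\!\int_{\supp Y}(1+|H|^2)\dd\mu_s\dd s\bigg)^{1/2}\to0\quad\text{as }t\downarrow0.
\]
Hence $\int\nabla\cdot Y\dd\mu_{0+}=0$ for all such $Y$. As $\mu_{0+}$ is supported in $\Pi$, the last claim follows.
\end{proof}

Fix $\tau:=\frac1{4n}$ and a radial function $\varphi\in C^\infty_{\mathrm{cpt}}(B_{1/2};[0,1])$ with $\varphi=1$ in $B_{1/4}$. For phases $a,b$, possibly equal, let $\chi^{a,b}$ equal $\ee_a$ in $\{x_d>0\}$ and $\ee_b$ in $\{x_d<0\}$. We give the set of pairs $(\chi,\mu)$ on $B_1$ with $\mu_\chi\leq\mu$ the metrizable topology of $L^1_{\mathrm{loc}}$ and weak-$*$ convergence. The point of the next result is that the right hand side of~\eqref{eq:gain} does not depend on the radius $\rho$ of the cut.

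\begin{proposition}[Energy released by one cut]\label{prop:local}
Let $\theta>\sigma_{a,b}$ and $\rho\in(0,\frac18)$. There are $h\in(0,\rho)$, $\kappa>0$ and an open neighborhood $\mathcal N$ of $(\chi^{a,b},\theta\Hm^n\res\Pi)$ with the following property.

Let $(\chi,\mu)\in\mathcal N$. Let $\chi'$ equal $\ee_a$ in $C:=\{|x'|\leq\rho,\ |x_d|\leq h\}$, and $\chi$ elsewhere. Let $(\mu'_t)$ be a relaxed flow in $B_1$ on $[0,\tau]$, with $\mu_0'=\mu_{\chi'}$ and with a source of mass at most $\kappa$. Then
\begin{equation}\label{eq:gain}
\mu(\varphi)-\mu'_\tau(\varphi)+\int_0^\tau\!\!\int H\cdot\nabla\varphi\dd\mu'_t\dd t\geq\frac{\theta-\sigma_{a,b}}2\int_\Pi\varphi\dd\Hm^n .
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: The hole.} Fix $h$, and let $W:=\{|x'|<\rho,\ h<x_d<2h\}$. The outer trace of $\chi$ on the top face of $C$ differs from $\ee_a$ in $L^1$ by at most
\[
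\frac1h\int_W|\chi-\ee_a|\dd x+|\nabla\chi|(W).
\]
This tends to zero as $(\chi,\mu)\to(\chi^{a,b},\theta\Hm^n\res\Pi)$, because $\mu(\overline W)\to0$. In the same way, the outer trace on the bottom face tends to $\ee_b$. With $Z:=\{|x'|<\rho,\ |x_d|<\frac14\}$ we also have $\mu(Z\setminus C)\to0$. Therefore $\mu_{\chi'}(Z)\to\sigma_{a,b}\omega_n\rho^n$.

\textit{Step 2: Compactness.} Suppose that the assertion fails. For $m\geq2$ take $h=\rho/m$ and $\kappa=1/m$. Take a neighborhood of diameter at most $1/m$ in which $\mu_{\chi'}(Z)\leq\sigma_{a,b}\omega_n\rho^n+1/m$, and choose a pair and a flow which violate~\eqref{eq:gain}.

The function $\phi=(\frac9{10}-|x|^2-2nt)_+^4$ satisfies $\partial_t\phi\leq(\mathrm{Id}-\nu\otimes\nu):\nabla^2\phi$ for all unit vectors $\nu$. Testing~\eqref{eq:brakke} with it bounds the masses of these flows in $B_{1/2}$ on $[0,\tau]$. By Lemma~\ref{lem:compact}, a subsequence converges to a relaxed flow $(\mu'_t)$ without source in $B_{1/2}$.

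Since $\mu_{\chi'}\leq\mu+\bar\sigma\Hm^n\res\partial C$, the limit measure $\mu_0'$ is supported in $\Pi$. Moreover $\mu_0'(Z)\leq\sigma_{a,b}\omega_n\rho^n$. Lemma~\ref{lem:burst} therefore gives $\mu'_{0+}\leq\sigma_{a,b}\Hm^n\res\Pi$ in all of $B_{1/2}$. By~\eqref{eq:brakke}, the limit of the left hand sides of~\eqref{eq:gain} is at least
\[
\theta\int_\Pi\varphi\dd\Hm^n-\mu'_{0+}(\varphi)\geq(\theta-\sigma_{a,b})\int_\Pi\varphi\dd\Hm^n,
\]
a contradiction.
\end{proof}

\section{Global construction: Proof of Theorem~\ref{thm:main} i) and ii)}\label{sec:global}

Put $E_0:=E[\chi^0]$, $M:=E_0+1$ and $c_0:=4^{-n-2}$. A \emph{state} is a pair $(\chi,\mu)$ of a partition of $\R^d$ and a Radon measure with
\[
\mu_\chi\leq\mu,\qquad \supp\mu\subset\overline{B_{R_0+1}},\qquad\mu(\R^d)\leq M .
\]
The states form a compact metrizable space. The mass $\mu(\R^d)$ is continuous on it, and the hidden energy $\mu(\R^d)-E[\chi]$ is upper semicontinuous.

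We will intervene in the flow on levels $k=1,2,\dots$, where level $k$ responds to a hidden energy of at least $1/k$. It may intervene at most $m_k$ times, and each intervention lasts for a time $\delta_k$. Here $N_0:=0$ and
\begin{equation}\label{eq:numbers}
m_k:=N_{k-1}+\lceil kM/c_0\rceil+1,\qquad N_k:=N_{k-1}+m_k,\qquad\delta_k:=4^{-k}N_k^{-2}.
\end{equation}

\subsection{Choice of the rules}
By induction on $k$ we select finitely many \emph{rules of level $k$}, each of which includes a finite family of disjoint cuts, and numbers $\kappa_k,\gamma_k>0$. Let $\gamma_0:=1$, and suppose that the levels below $k$ have been treated. Choose $\eta_k>0$ such that
\begin{equation}\label{eq:eta}
m_k\eta_k\leq2^{-k}\min\{\varepsilon/k,\ c_0/k,\ g(1/k),\ \delta_k^n,\ \kappa_1,\dots,\kappa_{k-1}\}.
\end{equation}

A \emph{history of level $k$} is a list $p=(p_1,\dots,p_{k-1})$ in which each $p_j$ is either void or a rule of level $j$ together with an age in $[\delta_k,\delta_j]$. The histories form a compact space. Let $G^a(p)$ be the union of the buffers, at the given ages, of all cuts of phase $a$ in these rules. Let $\mathcal Y_k$ be the set of triples $(\chi,\mu,p)$, consisting of a state and a history, such that
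\begin{equation}\label{eq:Y}
\chi=\ee_a\text{ in }G^a(p),\qquad\dist(G^a(p),G^b(p))\geq\gamma_{k-1}\qquad\text{for all }a\neq b .
\end{equation}
This set is compact by Lemma~\ref{lem:buffer}~ii). Let $\mathcal A_k\subset\mathcal Y_k$ be defined by the conditions
\begin{equation}\label{eq:A}
\begin{gathered}
\mu\text{ is admissible, with total first variation at most }k,\\
\mu(\R^d)-E[\chi]\geq1/k,\qquad\mu(\R^d)\leq E_0-2/k .
\end{gathered}
\end{equation}
By (A), the set $\mathcal A_k$ is compact as well.

\begin{proposition}\label{prop:rule}
For each $(\chi,\mu,p)\in\mathcal A_k$ there are an open neighborhood $O\subset\mathcal Y_k$, numbers $\kappa,\gamma>0$, and finitely many cuts $(C_i,a_i)$ of total cost at most $\eta_k$, lying in disjoint balls $B_{R_i}(x_i)$ with $R_i\leq\delta_k$, such that for all $(\tilde\chi,\tilde\mu,\tilde p)\in O$ the following holds.
\begin{itemize}[leftmargin=0.7cm]
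\item[i)] We have $\tilde\mu(\R^d)<E_0-1/k$, and $\tilde\mu(B_{R_i}(x_i))>0$ for all $i$.
\item[ii)] Each $C_i$ has distance at least $\gamma$ from the other cuts and from all $G^c(\tilde p)$ with $c\neq a_i$.
\item[iii)] Let $(\mu_t)$ be a compactly supported relaxed flow in $\R^d$ on $[0,\delta_k]$. Suppose that on some initial interval the flow and its source $S$ are those of Construction~\ref{con:cut}, applied to $(\tilde\chi,\tilde\mu)$ and these cuts. Suppose that $\mu_t$ vanishes in their buffers for all $t\in(0,\delta_k]$, and that $S(\R^d\times(0,\delta_k])\leq\kappa$. Then
\[
\mu_{\delta_k}(\R^d)\leq\tilde\mu(\R^d)-c_0/k .
\]
\end{itemize}
\end{proposition}

A \emph{rule} consists of such a set $O$ and such a family of cuts. Given the proposition, we cover $\mathcal A_k$ by finitely many of the sets $O$. The corresponding rules are the rules of level $k$. We let $\kappa_k$ be the minimum of $1$ and their constants $\kappa$, and $\gamma_k$ the minimum of $\gamma_{k-1}$ and their constants $\gamma$. This completes the induction.

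\begin{proof}
\textit{Step 1: Choice of the cuts.} Write $\mu=\theta\Hm^n\res\Sigma$. We use the structure of Caccioppoli partitions~\cite[Theorem~4.17]{AFP} and the locality of approximate tangent planes. At $(\mu-\mu_\chi)$-a.e.\ point $x$, the blow-ups of $(\chi,\mu)$ converge in suitable orthonormal coordinates to $(\chi^{a,b},\theta(x)\Hm^n\res\Pi)$ for some $a,b$, and $\mu-\mu_\chi$ has $n$-dimensional density $\theta(x)-\sigma_{a,b}>0$. We discard the finitely many extinction points of the cuts in $p$.

By~\eqref{eq:Y}, $x\in\overline{G^c(p)}$ for at most one phase $c$. If there is such a phase, then $c\in\{a,b\}$ by Lemma~\ref{lem:buffer}~i), and we orient the coordinates so that $a=c$.

Let $\rho\in(0,\frac18)$, to be fixed below independently of $x$. Take $h$ and $\mathcal N$ from Proposition~\ref{prop:local} for the data $\theta(x),a,b,\rho$. For all small $R\leq\delta_k$, the blow-up at scale $R$ lies in $\mathcal N$, the ball $\overline{B_R(x)}$ misses the extinction points and all $\overline{G^c(p)}$ with $c\neq a$, and
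\begin{equation}\label{eq:ball}
\omega_nR^n\leq2\mu(B_R(x)),\qquad(\mu-\mu_\chi)\big(\overline{B_R(x)}\big)\leq2(\theta(x)-\sigma_{a,b})\omega_nR^n .
\end{equation}
By the Vitali--Besicovitch theorem, finitely many disjoint closed balls $\overline{B_{R_i}(x_i)}$ of this kind carry at least half of the mass of $\mu-\mu_\chi$. Let $a_i,b_i$ be the phases at $x_i$. Let $C_i$ and $\varphi_i$ be the cylinder of Proposition~\ref{prop:local} and the function $\varphi$, transferred to $B_{R_i}(x_i)$. The cost of the cuts $(C_i,a_i)$ is at most $C\bar\sigma\rho^n\sum_iR_i^n\leq C\bar\sigma\rho^nM$ with $C=C(d)$. We fix $\rho$ so that this is at most $\eta_k$.

By Lemma~\ref{lem:buffer}~ii), there are $O$ and $\gamma$ such that i) and ii) hold in $O$. We shrink $O$ so that for each $i$ the blow-up of $(\tilde\chi,\tilde\mu)$ at $x_i$ and scale $R_i$ remains in the corresponding set $\mathcal N$. Finally, we choose $\kappa\leq c_0/(2k)$ so small that each $\kappa R_i^{-n}$ is below the corresponding bound for the source in Proposition~\ref{prop:local}.

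\textit{Step 2: The flow outside the two halves.} Let $(\mu_t)$ be as in iii), and fix $i$. In $B_{R_i}(x_i)$ define $\mu'_0:=\mu_{\tilde\chi'}$ and
\[
\mu'_t:=\mu_t\res\big(\R^d\setminus((D^+_i)_t\cup(D_i^-)_t)\big),\qquad t>0 .
\]
We claim that this is a relaxed flow with source $S\res\{t>0\}$. For small times it is the free flow from $\tilde\chi'$. Near any $t_0>0$, Lemma~\ref{lem:buffer}~i) provides a smooth function $0\leq\zeta\leq1$, independent of $t$, which vanishes near $(D_i^\pm)_t$ and equals one near $\R^d\setminus\inte(C_i)_t$. Since $\mu_t$ vanishes in the buffer, $\mu'_t=\zeta\mu_t$ and $\nabla\zeta=0$ on $\supp\mu_t$. Testing~\eqref{eq:brakke} with $\zeta\phi$ proves the claim near $t_0$. To conclude, subdivide a given interval at times which carry no mass of $S$.

\textit{Step 3: Proof of iii).} For $\psi\in C^1(\R^d)$ put
\[
L_{[s,t]}(\psi):=\mu_s(\psi)-\mu_t(\psi)+\int_s^t\!\!\int H\cdot\nabla\psi\dd\mu_r\dd r,
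\]
and recall that $\mu_0=\tilde\mu$. This expression is linear in $\psi$ and additive in the interval. If $\psi\geq0$, it is at least $-\int_{\R^d\times[s,t]}\psi\dd S$.

Let $t_i:=\tau R_i^2<\delta_k$. Since $C_i\subset B_{R_i/4}(x_i)$, the cut is extinct before $t_i$, and $\nabla\varphi_i=0$ on $C_i$. Hence $L_{[0,t_i]}(\varphi_i)$ is the left hand side of~\eqref{eq:gain}, at scale $R_i$, for the flow of Step~2. Together with~\eqref{eq:ball} this gives
\[
L_{[0,t_i]}(\varphi_i)\geq\tfrac12(\theta(x_i)-\sigma_{a_i,b_i})\,4^{-n}\omega_nR_i^n\geq4^{-n-1}(\mu-\mu_\chi)\big(\overline{B_{R_i}(x_i)}\big).
\]
By~\eqref{eq:A}, the sum over $i$ is at least $2c_0/k$. Therefore
\begin{align*}
\tilde\mu(\R^d)-\mu_{\delta_k}(\R^d)&=\sum_iL_{[0,t_i]}(\varphi_i)+\sum_iL_{[t_i,\delta_k]}(\varphi_i)+L_{[0,\delta_k]}\Big(1-\sum_i\varphi_i\Big)\\
&\geq 2c_0/k-\eta_k-\kappa\geq c_0/k .\qedhere
\end{align*}
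\end{proof}

\subsection{The approximating flows}

\begin{construction}[Flow with $K$ levels]\label{con:K}
Fix $K\in\mathbb N$. We build a flow $(\chi^K(t),\mu^K_t)$ from a free flow of $\chi^0$ by finitely many interventions. An \emph{intervention of level $k$} at time $s$ replaces the flow after time $s$ by the flow of Construction~\ref{con:cut}, applied to $(\chi^K(s),\mu^K_s)$ and the cuts of a rule of level $k$. Thus $\mu^K_s$ is the measure before the intervention, and the source at time $s$ is not needed in~\eqref{eq:brakke} if $t_2=s$.

An intervention of level $j$ at time $s$ is \emph{active} at time $t$ if $s<t\leq s+\delta_j$ and no intervention of a level below $j$ takes place in $(s,t)$. Level $k$ is \emph{ready} at time $t\geq1/k$ if:
\begin{itemize}[leftmargin=0.7cm]
\item[a)] it has intervened fewer than $m_k$ times before $t$;
\item[b)] no intervention of a level $\leq k$ takes place in $(t-\delta_k,t)$;
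\item[c)] $(\chi^K(t),\mu^K_t,p^K_k(t))$ belongs to the set $O$ of a rule of level $k$. Here $p^K_k(t)$ lists the rules and ages of the active interventions of levels below $k$.
\end{itemize}
Only ready levels will intervene. Hence at most one intervention per level is active at any time, and b) ensures that $p^K_k(t)$ is a history of level $k$.

Suppose that the last intervention so far took place at time $s$, with $s=0$ at the start. Let $A$ be the set of times $t>s$ at which some level $k\leq K$ is ready. If $A$ is empty, we stop. Otherwise we choose $t\in A$ with $t<\inf A+\delta_K$, and let a ready level $k\leq K$ intervene at time $t$ with a rule as in c). By a), the procedure stops after at most $N_K$ interventions. The result is a relaxed flow on $[0,\infty)$ which carries $\chi^K$. We denote its source by $S^K$. \hfill$\diamondsuit$
\end{construction}

\begin{lemma}\label{lem:K}
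The flow of Construction~\ref{con:K} has the following properties.
\begin{itemize}[leftmargin=0.7cm]
\item[i)] Each $(\chi^K(t),\mu^K_t)$ is a state, and the buffers of all active interventions are respected. Whenever b) holds, the triple in c) belongs to $\mathcal Y_k$.
\item[ii)] Each level $k$ intervenes fewer than $m_k$ times. In other words, a) always holds.
\item[iii)] For all $T>0$, $\ \mu^K_T(\R^d)+(1-\varepsilon)\int_0^T\!\int|H^K|^2\dd\mu_t^K\dd t\leq E_0$.
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1: Proof of i).} The total source is at most $\sum_km_k\eta_k\leq1$, so the mass is at most $M$. Between interventions the support does not leave any ball which contains it. By Proposition~\ref{prop:rule}~i), an intervention of level $k$ increases the necessary radius by at most $2\delta_k$, and $\sum_k2m_k\delta_k\leq1$. So we always have a state.

We prove by induction over the interventions that active buffers are respected, and that active buffers of different phases and of levels $\leq j$ have distance at least $\gamma_j$. Let level $k$ intervene at time $t$. The only earlier interventions which remain active afterwards are listed in $p_k^K(t)$. Their buffers continue to be respected, by Proposition~\ref{prop:rule}~ii) and property $(*)$. By Proposition~\ref{prop:rule}~ii) and Lemma~\ref{lem:buffer}~iv), the new buffers keep distance $\gamma_k$ for all later times from each other, and from those listed buffers whose phase is different. This completes the induction and gives~\eqref{eq:Y}.

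\textit{Step 2: Proof of ii).} The intervals $(t,t+\delta_k]$ which follow the interventions of level $k$ are disjoint. At most $N_{k-1}$ of them contain an intervention of a lower level. In each of the others the intervention stays active, and the sources in $(t,t+\delta_k)$ come from higher levels. By~\eqref{eq:eta} these sources have mass at most $\kappa_k$. Proposition~\ref{prop:rule}~iii) shows that the mass drops by at least $c_0/k$ over the interval.

The total increase of $t\mapsto\mu^K_t(\R^d)$ is at most $1$, so its total decrease is at most $M$. Hence level $k$ intervenes at most $N_{k-1}+kM/c_0<m_k$ times.

\textit{Step 3: Proof of iii).} Put $D:=E_0-\inf_{t\leq T}\mu^K_t(\R^d)$ and $s:=S^K(\R^d\times[0,T])$. If level $k$ intervenes in $[0,T]$, then $D>1/k$ by Proposition~\ref{prop:rule}~i). So~\eqref{eq:eta} gives $s\leq\varepsilon D$. By~\eqref{eq:brakke} we have $\mu^K_T(\R^d)\leq E_0-D+s\leq E_0-(1-\varepsilon)D$, and therefore
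\[
\int_0^T\!\!\int|H^K|^2\dd\mu^K_t\dd t\leq E_0-\mu^K_T(\R^d)+\varepsilon D\leq\frac{E_0-\mu_T^K(\R^d)}{1-\varepsilon}.\qedhere
\]
\end{proof}

\subsection{Passage to the limit}
By Lemma~\ref{lem:compact}, along a subsequence $K\to\infty$ the flows converge to a relaxed flow $(\mu_t)$ on $[0,\infty)$ with a source $S$. It carries a family $\chi$, and $\chi(0)=\chi^0$, $\mu_0=\mu_{\chi^0}$. Lemma~\ref{lem:K}~iii) gives
\begin{equation}\label{eq:limitEDI}
\mu_T(\R^d)+(1-\varepsilon)\int_0^T\!\!\int|H|^2\dd\mu_t\dd t\leq E_0\qquad\text{for all }T>0.
\end{equation}
We may assume that for each level the sources converge, and the intervention times converge in $[0,\infty]$. Since $\sum_km_k\eta_k<\infty$, we have $S=\sum_kS_k$. Here $S_k$ has mass at most $m_k\eta_k$ and is concentrated on at most $m_k$ times, all of them $\geq1/k$. In particular, $S(\R^d\times[0,t])\leq\sum_{k\geq1/t}2^{-k}g(1/k)\leq g(t)$.

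\begin{lemma}\label{lem:nohidden}
We have $\mu_t=\mu_{\chi(t)}$ for a.e.\ $t$.
\end{lemma}

\begin{proof}
Let $\mathcal T_k$ be the set of times $t\geq1/k$ at which $(\chi(t),\mu_t)$ satisfies~\eqref{eq:A}. These sets increase with $k$. If $\mu_t(\R^d)=E_0$, then $H=0$ up to time $t$ by~\eqref{eq:limitEDI}. In that case $\chi(t)=\chi^0$ by Lemma~\ref{lem:transport}, and so $\mu_t=\mu_{\chi(t)}$. Hence almost every $t$ with $\mu_t\neq\mu_{\chi(t)}$ belongs to some $\mathcal T_k$. It suffices to show that $|\mathcal T_k|\to0$.

For $K\geq k$ let $J^K$ be the union of the intervals $[s,s+\delta_k]$, where $s$ runs through the intervention times of levels $\leq k$ in the $K$th flow, and of the intervals $[s-\delta_K,s]$, where $s$ runs through all its intervention times. Then $|J^K|\leq N_k\delta_k+N_K\delta_K$. At a time outside $J^K$, condition b) holds. By the choice of the intervention times, level $k$ is nevertheless not ready.

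Let $t\in\mathcal T_k$, and suppose that $t\notin J^K$ for infinitely many $K$. By Lemma~\ref{lem:K}~i), along a further subsequence the triples $(\chi^K(t),\mu_t^K,p^K_k(t))$ converge in $\mathcal Y_k$ to some $(\chi(t),\mu_t,p)$. This limit lies in $\mathcal A_k$, and hence in the open set $O$ of a rule of level $k$. So c) holds for large $K$. By Lemma~\ref{lem:K}~ii), level $k$ is then ready at time $t$, a contradiction.

Thus $\mathcal T_k\subset\liminf_KJ^K$, and Fatou's lemma gives $|\mathcal T_k|\leq N_k\delta_k\leq4^{-k}$.
\end{proof}

Put $V:=H$. Then~\eqref{eq:transport} is Lemma~\ref{lem:transport}. By Lemma~\ref{lem:nohidden}, \eqref{eq:motion} is the first variation formula for $\mu_t$. Since $\mu_{\chi(t)}\leq\mu_t$ for all $t$, with equality for $t=0$ and for a.e.\ $t$, the inequalities~\eqref{eq:EDI} and~\eqref{eq:localEDI} follow from~\eqref{eq:limitEDI} and~\eqref{eq:brakke}. \qed

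\section{Almost everywhere smoothness: Proof of Theorem~\ref{thm:main} iii)}\label{sec:regularity}

Now let all surface tensions equal one. In view of (R) and Lemma~\ref{lem:nohidden}, it suffices to show that $\mu_t\dd t$-a.e.\ point has a neighborhood in which $S$ vanishes. The idea is that a cut near a flat interface can only be caused by an earlier cut very close to it, and that chains of such cuts are short.

Distances in space-time are parabolic, that is, $\dist((x,s),(y,t))=\max\{|x-y|,|s-t|^{1/2}\}$. We write $Q_r(X)$ for the corresponding open balls. For $X=(x,s)$ and $t<s$ put
\begin{gather*}
\Phi_X(y,t):=(4\pi(s-t))^{-n/2}e^{-|y-x|^2/4(s-t)},\qquad\Theta_X(t):=\mu_t(\Phi_X(\cdot,t)),\\
U_X(t):=\max_a\ (4\pi(s-t))^{-1/2}\int\chi_a(y,t)\Phi_X(y,t)\dd y .
\end{gather*}
Thus $U_X$ is the largest Gaussian volume fraction of a phase. It is continuous in $t$. Note that $\Phi_X\leq C\dist(X,\cdot)^{-n}$. Since $H$ is normal, testing~\eqref{eq:brakke} with $\Phi_X$ gives Huisken's monotonicity formula~\cite{Hu2} in the form
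\begin{equation}\label{eq:huisken}
\Theta_X(t_2)+\int_{t_1}^{t_2}\!\!\int\Big|H+\frac{(y-x)^\perp}{2(s-t)}\Big|^2\Phi_X\dd\mu_t\dd t\leq\Theta_X(t_1)+\int_{\R^d\times[t_1,t_2]}\Phi_X\dd S .
\end{equation}

\begin{lemma}\label{lem:gap}
There is $\beta_0\in(0,\frac12)$ with the following property. Let $X=(x,s)$ and $J=[s-4r^2,s-r^2]$. Suppose that a compactly supported relaxed flow on $J$, which carries $\chi$, satisfies $|\Theta_X-1|\leq\beta_0$ on $J$ and $\int\Phi_X\dd S\leq\beta_0$. Then $U_X\neq\frac34$ on $J$.
\end{lemma}

\begin{proof}
We may take $X=0$ and $r=1$. If the claim fails, Lemma~\ref{lem:compact} and~\eqref{eq:huisken} give a limit flow with $\Theta_0\leq1$ and $H=y^\perp/2t$, for which $U_0$ takes the value $\frac34$.

For a.e.\ time, the measure of this flow is supported in a hyperplane through the origin. We recall the standard argument. Such a measure generates a self-similarly shrinking Brakke flow $(\hat\mu_t)_{t<0}$. If it is not zero, let $y_0$ be a point at which $\hat\mu_{-1}$ has a tangent plane and density at least one, and put $Y=(y_0,-1)$. For $\hat\mu$, the function $\Theta_Y$ is nonincreasing and at least one. As $t\to-\infty$ it tends to $\Theta_0\leq1$ by dominated convergence, because $\Phi_Y/\Phi_0$ is bounded for $t\leq-2$. So $\Theta_Y$ is constant, and $y^\perp/t=(y-y_0)^\perp/(t+1)$ for a.e.\ $t<-1$. After rescaling, this reads $w^\perp=\sqrt{-t}\,y_0^\perp$ for $\hat\mu_{-1}$-a.e.\ $w$. Varying $t$ shows that $y_0$ lies in almost every tangent plane. Applying this to a countable dense set of points $y_0$ proves the assertion.

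Consequently $U_0\in\{\frac12,1\}$ for a.e.\ time, and by continuity for all times. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} iii)]
\textit{Step 1: A refinement of the rules.} Consider a center $x_i$ in the proof of Proposition~\ref{prop:rule}. Densities are now integers, so either $\theta(x_i)\geq2$, or $\theta(x_i)=1$ and $a_i=b_i$. Regard $(\chi,\mu)$ as a time slice at time $t$. For a sufficiently small $s_i\in(0,R_i]$, the point $X=(x_i,t+s_i^2)$ then satisfies
\begin{equation}\label{eq:probe}
\Theta_X(t)>\tfrac32,\qquad\text{or}\qquad\Theta_X(t)>1-\tfrac1k\ \text{ and }\ U_X(t)>\tfrac34 .
\end{equation}
This is an open condition on the state. We carry out the construction of Section~\ref{sec:global} with neighborhoods $O$ so small that it holds throughout $O$. If the cut $C_i$ is made at time $t$, we call $X$ its \emph{probe}. The probe has distance at most $\delta_k$ from each point of $C_i\times\{t\}$.

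\textit{Step 2: Typical points of the limit flow.} Put $m:=\mu_t\dd t$. By~\eqref{eq:brakke}, the distribution $\Lambda:=2S-\partial_tm-\nabla\cdot(Hm)$ is a finite measure. It dominates both $|H|^2m$ and $|\partial_tm+\nabla\cdot(Hm)|$. Let $r_k:=2^{-k}/N_k$. Almost every $t_0>0$ has the following properties:
\begin{itemize}[leftmargin=0.7cm]
\item $\mu_{t_0}=\mu_{\chi(t_0)}$, the map $t\mapsto\mu_t$ is continuous at $t_0$, and $\Lambda(\R^d\times\{t_0\})=0$;
\item for all large $k$, the limiting intervention times of levels $\leq k$ differ from $t_0$ by more than $2r_k^2$.
\end{itemize}
The second property follows from the Borel--Cantelli lemma, since $\sum_kN_kr_k^2<\infty$.

Fix such a $t_0$. Apply the upper density estimate~\cite[Theorem~2.56]{AFP} to the spatial marginal of $\Lambda\res\{|t-t_0|<s\}$, and let $s\to0$. This shows that $\Lambda(Q_r(x_0,t_0))=o(r^n)$ for $\Hm^n$-a.e.\ $x_0$. Fix such a point $X_0=(x_0,t_0)$ at which, in addition, $(\chi(t_0),\mu_{t_0})$ blows up to a flat interface of density one.

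Let $r\to0$ in such a way that $t\mapsto\mu_t$ is continuous at $t_0-r^2$, and let $\dist(X,X_0)=o(r)$. We claim that
\begin{equation}\label{eq:typical}
\Theta_X(t_0-r^2)\to1,\qquad U_X(t_0-r^2)\to\tfrac12 .
\end{equation}
Put $\phi:=\Phi_X(\cdot,t_0-r^2)$. Then $\mu_{t_0}(\phi)\to1$, and summation over dyadic annuli gives
\[
e:=\int_{\R^d\times[t_0-r^2,t_0]}\Big(\phi+r^2\frac{|\nabla\phi|^2}\phi\Big)\dd\Lambda\to0 .
\]
Let $A$ be the supremum of $\mu_t(\phi)$ over the continuity times $t\in[t_0-r^2,t_0]$. At these times the Cauchy--Schwarz inequality gives $|\mu_t(\phi)-\mu_{t_0}(\phi)|\leq e+\sqrt{Ae}$. Hence $A\to1$, and the first claim follows. By Lemma~\ref{lem:transport}, $r^{-1}\int\chi_a\phi\dd y$ varies by at most $\sqrt{Ae}$ on $[t_0-r^2,t_0]$. This gives the second claim.

\textit{Step 3: Chains of cuts.} Fix a large $k$, and $r\in[r_k/2,r_k]$ as in Step~2. For all large $K$, the $K$th flow has no intervention of level $\leq k$ in $[t_0-r^2,t_0+r^2]$. By~\eqref{eq:typical} it also satisfies
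\begin{equation}\label{eq:top}
\Theta_X(t_0-r^2)\leq1+\tfrac{\beta_0}2,\quad U_X(t_0-r^2)<\tfrac34\qquad\text{if }\dist(X,X_0)\leq2^{1-k}r_k .
\end{equation}
We show that none of its cuts meets $Q_{2^{-k}r_k}(X_0)$. Then $S$ vanishes in this set, as required.

Suppose that some cut does meet it, and start from the probe of this cut. Whenever the current probe is within distance $\delta_j$ of a cut of some level $j$, made strictly before the current cut and not before $t_0-r^2$, pass to the probe of that cut. Only levels $j>k$ occur, and each intervention is visited at most once. So the process ends at the probe $X$ of a cut made at some time $t_1$, and by~\eqref{eq:numbers}
\[
\dist(X,X_0)\leq2^{-k}r_k+\sum_{j>k}2m_j\delta_j\leq2^{1-k}r_k .
\]
Since the process has ended, \eqref{eq:eta} gives
\[
\int_{\R^d\times[t_0-r^2,t_1)}\Phi_X\dd S^K\leq C\sum_{j>k}m_j\eta_j\delta_j^{-n}\leq C2^{-k}\leq\frac{\beta_0}2 .
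\]

By~\eqref{eq:huisken} and~\eqref{eq:top}, $\Theta_X\leq1+\beta_0<\frac32$ on $[t_0-r^2,t_1]$. Thus the second alternative of~\eqref{eq:probe} holds at time $t_1$, with a level above $k$. Using~\eqref{eq:huisken} again, we get $\Theta_X\geq1-\frac1k-\frac{\beta_0}2\geq1-\beta_0$ on this interval. Moreover $U_X$ takes the value $\frac34$ on it, by continuity. As $\delta_{k+1}\leq2^{-k}r$, the interval is a union of intervals of the form considered in Lemma~\ref{lem:gap}. This contradicts that lemma.
\end{proof}

\section{The sharp energy inequality: Proof of Theorem~\ref{thm:dense}}

For a BV solution put
\[
F(t):=E[\chi(t)]+\int_0^t\!\!\int|V|^2\dd\mu_{\chi(s)}\dd s-E[\chi(0)].
\]
We first construct a two-phase solution for which $F$ becomes negative: at a small cost, two nearby spheres are steered so that they cancel in finite time. Let $T:=\frac1{4n}$, $R(t):=\sqrt{1-2nt}$ and $c_1:=\Hm^n(\partial B_{R(T)})$.

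\begin{lemma}\label{lem:cell}
For every $\eta\in(0,c_1)$ there is a two-phase BV solution with unit surface tension which starts from a spherical shell, has its interfaces in $B_2$, and satisfies
\[
F=0\text{ on }[0,T/2],\qquad F\leq\eta\text{ on }[0,T),\qquad F\leq-c_1\text{ on }[T,\infty).
\]
\end{lemma}

\begin{proof}
For $j\geq j_0$, with $j_0$ large, put $y_j:=4^{-j}$ and $t_j:=T-\sum_{i\geq j}i^{-2}>T/2$. Divide $\mathbb S^n$ into \emph{$j$-cells} of diameter at most $j^{-n-2}$, each containing a geodesic ball of radius $j^{-n-2}/4$. We construct convex bodies $A(t)$, $t<T$, with radial function $R(t)+v(\cdot,t)$. For $t\leq t_{j_0}$ let $A(t)$ be the shrinking ball with $v(\cdot,t_{j_0})=y_{j_0}$. We show by induction that at time $t_j$
\begin{equation}\label{eq:ind}
\begin{gathered}
B_{1/2}\subset A\subset B_2,\qquad\|v\|_{L^1}\leq2|\mathbb S^n|\,y_j,\\
\text{the mean of $v$ on each $j$-cell is at least }y_j/2.
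\end{gathered}
\end{equation}
The constants below depend only on $d$.

\textit{Step 1: Cutting off caps.} At time $t_j$ the function $v$ is uniformly Lipschitz, by convexity. So~\eqref{eq:ind} gives $|v|\leq\beta:=Cy_j^{1/(n+1)}$. Let $\xi$ be the center of the ball in a $j$-cell, and consider the caps $A\cap\{x\cdot\xi\geq p\}$ for $p\geq R-2\beta$. They have diameter at most $C\sqrt\beta$ and therefore lie over that cell. Removing the cap with $p=R-2\beta$ lowers $\int v$ by at least $c\beta^{1+n/2}$, which exceeds $\|v\|_{L^1}$. By continuity, we can remove one cap over each $j$-cell so that the mean of $v$ on each of them becomes exactly $y_{j+1}$. Afterwards $|v|\leq2\beta$ and $\|v\|_{L^1}\leq Cy_j$.

On $(t_j,t_{j+1}]$ we let the remaining convex body, which we call $A(t)$, and all the caps evolve separately as in (C). The caps vanish within a time $C\beta<t_{j+1}-t_j$.

\textit{Step 2: Proof of~\eqref{eq:ind} at time $t_{j+1}$.} Comparison with spheres gives $|v|\leq C\beta$ on this interval. Convexity then gives $|\nabla v|\leq C\sqrt\beta$ and $\|\nabla^2v\|_{L^1}\leq C$. The radial function $r=R+v$ solves
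\[
\partial_tr=\frac1{r^2}\Big(\Delta r-\frac{\nabla r\otimes\nabla r:\nabla^2r}{r^2+|\nabla r|^2}\Big)-\frac1r\Big(n+\frac{|\nabla r|^2}{r^2+|\nabla r|^2}\Big).
\]
Hence
\[
\partial_tv=R^{-2}(\Delta v+nv)+f,\qquad|f|\leq C\sqrt\beta\,(|v|+|\nabla v|+|\nabla^2v|),
\]
and in particular $\|f(t)\|_{L^1}\leq C\sqrt\beta$.

The equation for $v$ is also a homogeneous linear, uniformly parabolic equation whose coefficients are smooth functions of $(t,v,\nabla v)$. By interior estimates for quasilinear equations~\cite{Li}, these coefficients are uniformly H\"older continuous after rescaling parabolic cylinders of radius $\frac12\sqrt{t-t_j}$ with top at time $t$. Interior Schauder estimates then bound $(t-t_j)(|v|+|\nabla v|+|\nabla^2v|)$ at the top center of such a cylinder by a constant times the mean of $|v|$ on it. Let $\Gamma:=\sup_{t_j<t\leq t_{j+1}}\|v(t)\|_{L^1}$. Integration over $\mathbb S^n$ gives $\|f(t)\|_{L^1}\leq C\sqrt\beta\,\Gamma/(t-t_j)$.

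We use the first bound on $f$ for $t-t_j\leq y_j$, and the second one afterwards. This gives
\[
\int_{t_j}^{t_{j+1}}\|f\|_{L^1}\dd t\leq C\sqrt\beta\,(y_j+j\Gamma).
\]
Since $j\sqrt\beta$ is small, Duhamel's formula yields $\Gamma\leq Cy_j$. So $v(t_{j+1})$ differs from the solution with $f=0$ by at most $Cj\sqrt\beta\,y_j$ in $L^1$. The initial value of that solution is $y_{j+1}$ plus a function with mean zero on each $j$-cell and $L^1$ norm at most $Cy_j$. At times comparable to $j^{-2}$, the gradient of the heat kernel is at most $Cj^{n+1}$. Hence that solution equals $y_{j+1}(1+O(1/j))$ at time $t_{j+1}$, uniformly on $\mathbb S^n$. Now $j\sqrt\beta$ decays exponentially in $j$, while the measures of the cells decay polynomially. This proves~\eqref{eq:ind} at time $t_{j+1}$.

\textit{Step 3: The solution.} For $t<T$, let the first phase consist of the points which lie in an odd number of the following bodies: $A(t)$, $B_{R(t)}$, and the evolving caps. For $t\geq T$ let it be empty. This family is continuous in $L^1$, also at the times $t_j$ and $T$.

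Between these times the boundaries of the bodies are connected, and they are real-analytic because they move by mean curvature. They are pairwise distinct: the caps are small and disjoint, and $\partial A(t)=\partial B_{R(t)}$ would force $v(t_{j+1})=0$. So any two of them meet in an $\Hm^n$-null set, and $\mu_{\chi(t)}$ is the sum of their area measures. Hence~\eqref{eq:motion} holds with $V=H$, and~\eqref{eq:transport} follows from Lemma~\ref{lem:transport}.

The function $F$ vanishes up to $t_{j_0}$ and is constant on each $(t_j,t_{j+1}]$. At $t_j$ it increases by twice the area of the flat faces of the caps, which is at most $Cj^{n(n+2)}\beta^{n/2}$. For large $j_0$ these increments sum to less than $\eta$. At time $T$ the energy drops by $2c_1$, so $F\leq\eta-2c_1\leq-c_1$ from then on.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Take the solution of Lemma~\ref{lem:cell} with $\eta=2^{-n-1}c_1$. Let its outer phase be the exterior phase of $\chi^0$, and its inner phase any other one. This multiplies $F$ by a positive constant, which we suppress. For small $\lambda>0$, rescale the solution parabolically by the factors $\lambda_k:=2^{-k}\lambda$, $k\geq1$. Place these copies in disjoint balls, all contained in one ball of radius $8\lambda$ outside $\overline{B_{R_0+1}}$. Together they form a BV solution whose initial energy is at most $C\lambda^n$.

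Given $t>0$, let $k$ be the smallest index with $\lambda_k^2T\leq t$. Copy $k$ contributes at most $-c_1\lambda_k^n$ to $F(t)$. Copy $k-1$, if it exists, contributes at most $2^n\eta\lambda_k^n$. All other copies contribute at most zero. Hence
\[
F(t)\leq-\tfrac12c_1\lambda_k^n\leq-g(t),\qquad\text{where }g(t):=c\min\{t,\lambda^2\}^{n/2}
\]
with a small constant $c>0$.

Apply Theorem~\ref{thm:main} to $\chi^0$ with this $g$. By~\eqref{eq:localEDI} with $\phi=1$, the resulting solution satisfies $F(t)\leq g(t)$. Its interfaces stay in $\overline{B_{R_0+1}}$, away from the copies. The union of the two solutions is therefore a BV solution with $F\leq0$. For small $\lambda$, its initial datum has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

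\bibitem{AS} L.~Ambrosio and H.~M.~Soner. Level set approach to mean curvature flow in arbitrary codimension. \emph{J. Differential Geom.} 43 (1996).

\bibitem{ADMS} C.~A.~Antonini, A.~De Rosa, M.~Morini, and S.~Stuvard. Elliptic regularization for anisotropic mean curvature flow. arXiv:2611.27789.

\bibitem{Br} K.~A.~Brakke. \emph{The Motion of a Surface by Its Mean Curvature}. Princeton University Press, 1978.

\bibitem{DS} D.~De Gennaro and S.~Stuvard. The Brakke-BV structure of flat flows. arXiv:2610.15511.

\bibitem{ES1} L.~C.~Evans and J.~Spruck. Motion of level sets by mean curvature I. \emph{J. Differential Geom.} 33 (1991).

\bibitem{ES3} L.~C.~Evans and J.~Spruck. Motion of level sets by mean curvature III. \emph{J. Geom. Anal.} 2 (1992).

\bibitem{ES4} L.~C.~Evans and J.~Spruck. Motion of level sets by mean curvature IV. \emph{J. Geom. Anal.} 5 (1995).

\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~M.~Simon. The local structure of the energy landscape in multiphase mean curvature flow: Weak-strong uniqueness and stability of evolutions. arXiv:2003.05478v2.

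\bibitem{Fr} R.~M.~Friedberg. Two recursively enumerable sets of incomparable degrees of unsolvability. \emph{Proc. Nat. Acad. Sci. USA} 43 (1957).

\bibitem{GH} M.~Gage and R.~S.~Hamilton. The heat equation shrinking convex plane curves. \emph{J. Differential Geom.} 23 (1986).

\bibitem{HL} S.~Hensel and T.~Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. arXiv:2108.01733.

\bibitem{HL2} S.~Hensel and T.~Laux. A new varifold solution concept for mean curvature flow: Convergence of the Allen--Cahn equation and weak-strong uniqueness. arXiv:2109.04233.

\bibitem{Hu1} G.~Huisken. Flow by mean curvature of convex surfaces into spheres. \emph{J. Differential Geom.} 20 (1984).

\bibitem{Hu2} G.~Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31 (1990).

\bibitem{Il} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108 (1994), no.~520.

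\bibitem{KaT} K.~Kasai and Y.~Tonegawa. A general regularity theory for weak mean curvature flow. \emph{Calc. Var. Partial Differential Equations} 50 (2014).

\bibitem{KiT} L.~Kim and Y.~Tonegawa. On the mean curvature flow of grain boundaries. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{LO} T.~Laux and F.~Otto. Convergence of the thresholding scheme for multi-phase mean-curvature flow. \emph{Calc. Var. Partial Differential Equations} 55 (2016).

\bibitem{LSi} T.~Laux and T.~M.~Simon. Convergence of the Allen--Cahn equation to multiphase mean curvature flow. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{LT} T.~Laux and K.~Takasao. Convergence of a vector-valued Allen--Cahn system to Brakke's multiphase mean curvature flow. arXiv:2608.26842.

\bibitem{Li} G.~M.~Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{LS} S.~Luckhaus and T.~Sturzenhecker. Implicit time discretization for the mean curvature flow equation. \emph{Calc. Var. Partial Differential Equations} 3 (1995).

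\bibitem{MR} L.~Mugnai and M.~R\"oger. The Allen--Cahn action functional in higher dimensions. \emph{Interfaces Free Bound.} 10 (2008).

\bibitem{SW} F.~Schulze and B.~White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.} 758 (2020).

\bibitem{Si} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem{ST} S.~Stuvard and Y.~Tonegawa. On the existence of canonical multi-phase Brakke flows. \emph{Adv. Calc. Var.} 17 (2024).

\bibitem{SzW} L.~Sz\'ekelyhidi, Jr. and E.~Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{Ta} K.~Tashiro. Existence of BV flow via elliptic regularization. \emph{Hiroshima Math. J.} 54 (2024).

\bibitem{To} Y.~Tonegawa. A second derivative H\"older estimate for weak mean curvature flow. \emph{Adv. Calc. Var.} 7 (2014).

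\bibitem{UL} A.~Ullrich and T.~Laux. Generic level sets in mean curvature flow are BV solutions. \emph{J. Geom. Anal.} 34 (2024).

\bibitem{Wh} B.~White. The size of the singular set in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.} 13 (2000).

\end{thebibliography}

\end{document}
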